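\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{tikz}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cV}{\mathcal V}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\fin}{\hfill$\lrcorner$}

\begin{document}

\title[Quantum invariants of double branched covers]{Quantum invariants of double branched covers of the three sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

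\begin{abstract}
We compute the Witten--Reshetikhin--Turaev invariants of the double cover of the three sphere branched over an arbitrary link. Up to a phase given by the signature, the invariant at level $N$ is the value at a root of unity of the quantum $\so_N$ invariant of the link, colored by the spinor representation. The proof lifts orthogonal skein relations to Kauffman bracket relations in the cover. It follows that the finite type invariants of a link determine the Turaev--Viro invariants of its double branched cover. We also prove that the ${\rm SO}(3)$ quantum representations of the genus two mapping class group admit nontrivial deformations, for every odd order $r\ge5$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $L$ be an oriented link in $S^3$, let $\sigma(L)$ be its signature and let $\pi:\Sigma(L)\to S^3$ be the double cover branched over $L$. Quantum groups attach invariants to both objects. Those of $L$ are polynomials in a free parameter \cite{RT1}. Those of $\Sigma(L)$, the Witten--Reshetikhin--Turaev invariants $\tau_r$, are numbers defined only at roots of unity \cite{RT2, BHMV1}. Our purpose is to decide whether the invariants $\tau_r(\Sigma(L))$ can be recovered from the quantum polynomials and the signature of $L$.

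For classical invariants of $\Sigma(L)$, relations of this kind have a long history. Special values of the Jones and Kauffman polynomials describe the homology of $\Sigma(L)$ modulo $3$ and $5$ \cite{LM, J2}. More generally, the Gauss sums attached to $\Sigma(L)$ come from braid group representations \cite{GJ}, which were related to $\so_N$ at level two in \cite{RW}. Mullins \cite{Mu} expressed the Casson--Walker invariant of $\Sigma(L)$ through the Jones polynomial and the signature. Garoufalidis \cite{Ga} asked for an extension of this formula to more general invariants of three manifolds. With Kricker \cite{GK} he obtained one for the perturbative LMO invariant, in terms of a rational lift of the Kontsevich integral of a knot.

For the invariants $\tau_r$ themselves, the closest work concerns permutation gauging. Starting from a modular category, one builds a larger one, whose braid group representations encode the quantum representations of hyperelliptic mapping class groups \cite{BJQ, LR}. This construction takes the three dimensional theory as its input and has no free parameter. For the Fibonacci theory, however, the result is ${\rm SU}(2)$ at level $8$ \cite{CGPW}, and this contains in substance the case $r=5$ of the theorem below. To our knowledge, no formula was available for general $r$.

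Here is our answer. Given $N\ge3$, we denote by $S$ the spinor module of $U_q(\so_N)$, which is the sum of the two half spinor modules when $N$ is even. Let $P_N(L)$ be the invariant of $L$ colored by $S$, with total framing zero, normalized to be $1$ on the unknot. We put $r=N+2$ and fix a primitive root of unity $\zeta$ of order $2r$. Let $\tau_r$ be the invariant built from the Kauffman bracket with $A^2=-\zeta^{-1}$. It is the ${\rm SO}(3)$ invariant for odd $r$ and the ${\rm SU}(2)$ invariant for even $r$, and $\tau_r(S^3)=1$. Precise conventions are given in Section~\ref{section:basic}. The two families of invariants are related as follows (Theorem~\ref{thm:main}):

\begin{thm}\label{thm:mainintro}
For every $N\ge 3$ and every oriented link $L$, we have
\[
P_N(L)\big|_{q=\zeta}\;=\;\kappa^{\sigma(L)}\,\tau_{N+2}(\Sigma(L)),
\]
where $\kappa$ is the framing anomaly of $\tau_{N+2}$, a square root of $\zeta^{N(N-1)/2}$. In particular, if $L$ is a knot then
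\[
\tau_{N+2}(\Sigma(L))=\zeta^{-N(N-1)\sigma(L)/4}\,P_N(L)\big|_{q=\zeta}.
\]
\end{thm}

The proof uses diagrams in which strands colored by the vector module are allowed to end on $L$. The preimage of such strands is a framed link in $\Sigma(L)$, and the local relations of $\so_N$ become consequences of the Kauffman bracket relation (Lemma~\ref{lem:lift}). Away from $L$, this is the known fact that the square of the Jones polynomial is a specialization of the Kauffman polynomial \cite[Chapter 16]{Li}. We then write a band of a Seifert surface as a polynomial in a vector strand joining two spinor strands (Proposition~\ref{prop:band}). At $q=\zeta$, this polynomial acts as the surgery color (Corollary~\ref{cor:kirby}).

The local relations that we need are, up to normalization, those of McNamara and Savage \cite{MS}, and the operator given by a vector strand joining two spinor strands is due to Wenzl \cite{We1, We2}. We derive the required properties directly, in order to fix the constants. Skein modules of three manifolds with an involution are studied in a general setting in \cite{CJR}. The exchange of rank and level in Theorem~\ref{thm:mainintro} agrees with the duality between orthogonal and spin Chern--Simons theories found in physics \cite{CHS}, which is not used here.

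The coefficients of $P_N$ at $q=e^h$ are of finite type, so we obtain (Corollary~\ref{cor:vassiliev}):

\begin{cor}
The finite type invariants of $L$ determine the Turaev--Viro invariants of $\Sigma(L)$ associated with $\tau_r$, for all $r\geq 5$. Together with $\sigma(L)$, they determine $\tau_r(\Sigma(L))$.
\end{cor}

Finally, we turn to the double cover of the two sphere branched over six points. The local rigidity of quantum representations is a question raised by Funar \cite{Fu}. Godfard proved it for $r=5$ in genus at least three \cite{Go1}, and for prime $r$ in large genus \cite{Go2}. In genus two it always fails (Theorem~\ref{thm:genustwo}):

\begin{thm}\label{thm:genusintro}
Let $r=N+2\ge5$ be odd. The ${\rm SO}(3)$ quantum representation of order $r$ of the genus two mapping class group is projectively equivalent to the specialization at $q=\zeta$ of the action of the six strand braid group on the invariants of $S^{\otimes 6}$. It belongs to a nonconstant one parameter family of projective representations.
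\end{thm}

For $r=5$, this family is the five dimensional representation found by Jones \cite{J1}.

The remaining sections are arranged in the following way. Section~\ref{section:basic} fixes conventions for the two kinds of invariants. In Section~\ref{section:lift}, we lift diagrams to the branched cover and compare their values when the branch locus is the unknot. Section~\ref{section:bands} contains the computation of a band in terms of chords. We prove Theorem~\ref{thm:mainintro} in Section~\ref{section:cover} and Theorem~\ref{thm:genusintro} in Section~\ref{section:genustwo}.

\section{Basic definitions}\label{section:basic}

Throughout the text $N\ge3$, $n=\lfloor N/2\rfloor$ and $r=N+2$. Diagrams carry the blackboard framing and are read from bottom to top. Positive crossings and twists are right handed.

\subsection{Vector and spinor modules}\label{section:modules}

We write the weights of $\so_N$ in an orthonormal basis $\varepsilon_1,\dots,\varepsilon_n$, so that $\rho=\sum_i(N/2-i)\varepsilon_i$. We work in the ribbon category of finite dimensional $U_q(\so_N)$-modules of type one, over an algebraic closure of $\C(q^{1/4})$. Let $V$ be the vector module. Let $S$ be the spinor module, with $S=S^+\oplus S^-$ for even $N$. Their quantum dimensions are
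\[
d_V=1+\frac{q^{N-1}-q^{1-N}}{q-q^{-1}},\qquad d_S=\prod_{i=1}^n\big(q^{N/2-i}+q^{i-N/2}\big).
\]
The following facts are standard, see \cite{BK, RT1, Tu1}.
\begin{itemize}
\item The category is semisimple and tensor products decompose as for $\so_N$.
\item The twist acts on the simple module of highest weight $\lambda$ by $q^{(\lambda,\lambda+2\rho)}$. In particular, it acts on $V$ and on $S$ by the scalars $\theta_V=q^{N-1}$ and $\theta_S=q^{N(N-1)/8}$.
\item A zero framed loop colored by $V$ around a strand of highest weight $\lambda$ acts by
\begin{equation}\label{eq:loop}
\sum_{\mu}q^{2(\mu,\lambda+\rho)},
\end{equation}
where $\mu$ runs over the weights of $V$.
\item Strands colored by $V$ need no orientation. The positive crossing $X$ and the cup-cap $E_V$ on $V\otimes V$ satisfy
\begin{equation}\label{eq:kauffman}
X-X^{-1}=(q-q^{-1})(\id-E_V).
\end{equation}
\end{itemize}

A morphism $m:V\otimes S\to S$ is drawn as a $V$-strand ending on the left side of an oriented $S$-strand. Bending the $V$-strand upwards gives a morphism $m^\vee:S\to V\otimes S$, and we put $H=m^\vee m$. We denote by $B$ the positive double braiding on $V\otimes S$, see Figure~\ref{fig}.

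\begin{figure}[h]
\centering
\begin{tikzpicture}[scale=.9, spin/.style={very thick,->}, vect/.style={thick,blue}, cut/.style={preaction={draw=white,-,line width=5pt}}]
\begin{scope}
\draw[very thick] (0.8,0)--(0.8,1);
\draw[vect,cut] (0,0) to[out=90,in=-90] (1.4,1);
\draw[vect] (1.4,1) to[out=90,in=-90] (0,2);
\draw[spin,cut] (0.8,1)--(0.8,2);
\node at (0.6,-0.5) {$B$};
\end{scope}
\begin{scope}[xshift=3.3cm]
\draw[spin] (0.8,0)--(0.8,2);
\draw[vect] (0,0) to[out=90,in=180] (0.8,0.7);
\draw[vect] (0.8,1.3) to[out=180,in=-90] (0,2);
\node at (0.5,-0.5) {$H$};
\end{scope}
\begin{scope}[xshift=6.4cm]
\draw[spin] (0,2)--(0,0);
\draw[spin] (1.2,0)--(1.2,2);
\draw[vect] (0,1)--(1.2,1);
\node at (0.6,-0.5) {$C$};
\end{scope}
\begin{scope}[xshift=9.7cm]
\draw[spin] (0,2) arc(180:360:0.6);
\draw[spin] (1.2,0) arc(0:180:0.6);
\node at (0.6,-0.5) {$E$};
\end{scope}
\end{tikzpicture}
\caption{Oriented strands are colored by $S$, the others by $V$.}
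\label{fig}
\end{figure}

\begin{lemma}\label{lem:vertex}
Let $c=q^{-1}-q^{-N-1}$. We can choose $m$ so that $mm^\vee=c\cdot\id_S$. For this choice, $H^2=cH$ and
\begin{equation}\label{eq:clasp}
B=q\cdot\id-q^2H,\qquad B^{-1}=q^{-1}\cdot\id+q^NH.
\end{equation}
\end{lemma}

\begin{proof}
We have $V\otimes S\simeq S\oplus T$, where the highest weights of $T$ are obtained by adding $\varepsilon_1$ to those of $S$. The twist of $V\otimes S$ equals $\theta_V\theta_SB$. Hence $B$ acts by $q^{1-N}$ on the summand $S$ and by $q$ on $T$.

Take $m$ surjective. Then $m^\vee$ is injective, its image is the summand $S$, and $m$ vanishes on $T$. So $mm^\vee$ is an automorphism of $S$, which is a scalar if $N$ is odd. If $N$ is even, $m$ sends $V\otimes S^\pm$ to $S^\mp$. The quantum traces of $mm^\vee$ on $S^+$ and on $S^-$ are then the value of one and the same theta graph, with edges $V$, $S^+$, $S^-$. Since $S^+$ and $S^-$ have the same quantum dimension, $mm^\vee$ is again a scalar.

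We rescale $m$ to make this scalar equal to $c$. Then $H/c$ is the projection onto the summand $S$, and \eqref{eq:clasp} follows from $q-q^2c=q^{1-N}$ and $q^{-1}+q^Nc=q^{N-1}$.
\end{proof}

This choice of $m$ is kept from now on. For every $k\in\Z$, the lemma gives $B^k=q^k\cdot\id+b_kH$, where $b_k\in\Z[q^{\pm1}]$ and $b_kc=q^{k(1-N)}-q^k$. Let $O_k$ be the loop obtained by closing the $V$-strand of $B^k$ on the left. The closure of $H$ is $mm^\vee$, so $O_k$ acts on the $S$-strand by the scalar
\begin{equation}\label{eq:pk}
o_k=q^kd_V+b_kc=q^k(d_V-1)+q^{k(1-N)}.
\end{equation}

\subsection{Links with chords}

We represent a framing of an oriented link $L$ by a \emph{collar}, that is, a union of thin annuli joining $L$ to a parallel copy $L'$. We always require that ${\rm lk}(L,L')=0$. This holds for the collar given by a Seifert surface.

A \emph{link with chords} is a pair $(L,K)$, where $L$ is as above and $K\subset S^3$ is a disjoint union of annuli and rectangles. The rectangles are called \emph{chords}. The two short sides of each chord are arcs of $L$, and $K$ does not meet the collar elsewhere. The union of $K$ and the collar is an oriented surface, in which the chords lie on the left of $L$ and the collar on the right.

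Coloring the collar by $S$, the components of $K$ by $V$ and the ends of the chords by $m$, we get a ribbon graph. We denote by $P_N(L,K)$ its Reshetikhin--Turaev invariant divided by $d_S$, and we put $P_N(L)=P_N(L,\emptyset)$. Since the twist of $S$ is a scalar, $P_N(L,K)$ does not depend on the collar when $K$ has no chords.

\subsection{Invariants of three manifolds}\label{section:wrt}

Let $p=r$ if $r$ is odd and $p=2r$ if $r$ is even. We fix a primitive root of unity $A$ of order $2p$ and put
\[
\zeta=-A^{-2},\qquad \delta=-A^2-A^{-2}=\zeta+\zeta^{-1}.
\]
Then $\zeta$ is a primitive root of unity of order $2r$, and each such root arises in this way. We also fix a fourth root of $\zeta$. Let $\cO$ be the local ring of $\C[q^{1/4}]$ at this point. For $x\in\cO$, we write $x(\zeta)$ for its value. From $\zeta^{N+2}=-1$ we get
\begin{equation}\label{eq:special}
c(\zeta)=\delta,\qquad d_V(\zeta)=\delta^2,\qquad \theta_V(\zeta)=A^6.
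\end{equation}

The Kauffman bracket $\langle\;\rangle$ of framed links in $S^3$ takes the value $1$ on the empty link. It is determined by the relation
\[
\mathsf x=A\cdot\id+A^{-1}\mathsf e,
\]
where $\mathsf x$ is the positive crossing and $\mathsf e$ is the cup-cap, and by the value $\delta$ of a trivial circle. A positive twist multiplies it by $-A^3$. Given a framed link $\cL$ and a polynomial $g\in\C[z]$, we denote by $\cL(g)$ the linear combination of links obtained by decorating each component with $g$, where $z^k$ stands for $k$ parallel copies.

Let $\nu=\lfloor (p-1)/2\rfloor$ and $\lambda_j=-A^{2j+2}-A^{-2j-2}$. The numbers $\lambda_0=\delta,\lambda_1,\dots,\lambda_{\nu-1}$ are distinct. We put
\[
Q(z)=\prod_{j=0}^{\nu-1}(z-\lambda_j),\qquad \omega(z)=\sum_{j=0}^{\nu-1}s_j(\delta)s_j(z),
\]
where $s_0=1$, $s_1=z$ and $s_{j+1}=zs_j-s_{j-1}$. Let $U_\pm$ be the unknot with framing $\pm1$. We need the following results of \cite{BHMV1, BHMV2}.
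\begin{enumerate}
\item[(W1)] The bracket of a decorated link vanishes as soon as one component is decorated with a multiple of $Q$.
\item[(W2)] We have $\omega(\lambda_j)=0$ for $0<j<\nu$, and $\langle U_+(\omega)\rangle\langle U_-(\omega)\rangle=\omega(\delta)\neq0$.
\item[(W3)] Let $\cD$ be a square root of $\omega(\delta)$ and $\kappa=\langle U_+(\omega)\rangle/\cD$. Let $M$ be obtained by surgery on a framed link $\cL$ with $\ell$ components, whose linking matrix has signature ${\rm sign}(\cL)$. If $K$ is a framed link disjoint from $\cL$, then
\[
\tau_r(M,K)=\kappa^{-{\rm sign}(\cL)}\,\cD^{-\ell}\,\langle \cL(\omega)\cup K\rangle
\]
depends only on the pair $(M,K)$. Moreover, $\kappa^2=A^{-6-p(p+1)/2}$.
\end{enumerate}
We write $\tau_r(M)=\tau_r(M,\emptyset)$. Substituting $A^2=-\zeta^{-1}$ and $\zeta^r=-1$ in the last formula, one finds $\kappa^2=\zeta^{N(N-1)/2}$ for both parities of $r$. A change of sign of $\cD$ multiplies $\tau_r(M,K)$ by $(-1)^{b_1(M)}$. We will see in Theorem~\ref{thm:main} that $\cD=d_S(\zeta)$ is a possible choice, and this is the one used in the Introduction.

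\section{The lifting map}\label{section:lift}

We orient $\Sigma(L)$ so that $\pi$ preserves orientations. Given a link with chords $(L,K)$, we put
\[
\widetilde K=\pi^{-1}(K)\subset\Sigma(L).
\]
An annulus of $K$ lifts to one or two annuli. A chord lifts to two rectangles glued along their short sides, hence to one annulus. Thus $\widetilde K$ is a framed link. Notice that $k$ parallel copies of a chord lift to $k$ parallel copies of its lift.

In this section the branch locus is the zero framed unknot $U$. Then $\Sigma(U)=S^3$ and the bracket $\langle\widetilde K\rangle$ is defined.

\subsection{Local relations}

Half twists appear when we lift a diagram near $U$, so we first extend the bracket to links whose components are annuli or M\"obius bands. Fix $\mu$ with $\mu^2=-A^3$. If such a link is obtained from a diagram $\Gamma$ by inserting $h$ half twists, counted with signs, we give it the value $\mu^h\langle\Gamma\rangle$. This is an isotopy invariant. Indeed, let $w$ be the sum of the signs of the self-crossings of the components of $\Gamma$. Then $\mu^{-2w}\langle\Gamma\rangle$ is an invariant of the unframed link, and $w+h/2$ is the sum of the framings of the components. The bracket relation still holds in any ball.

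\begin{lemma}\label{lem:lift}
The function $K\mapsto\langle\widetilde K\rangle$ satisfies relation \eqref{eq:kauffman} and the first relation of \eqref{eq:clasp}, with $q=\zeta$. A positive twist on a component of $K$ multiplies it by $\theta_V(\zeta)$.
\end{lemma}

\begin{proof}
A ball disjoint from $U$ lifts to two copies of itself. So one twist lifts to two twists, which contribute $A^6=\theta_V(\zeta)$. In the same way, $X-X^{-1}$ lifts to
\[
(A\cdot\id+A^{-1}\mathsf e)^{\otimes2}-(A^{-1}\cdot\id+A\,\mathsf e)^{\otimes2}=(A^2-A^{-2})(\id\otimes\id-\mathsf e\otimes\mathsf e),
\]
where the two factors refer to the two balls. Since $A^2-A^{-2}=\zeta-\zeta^{-1}$, this is \eqref{eq:kauffman}.

Near a point of $U$, we take coordinates $(u,t)\in\C\times\mathbb R$ in which $U=\{u=0\}$ and $\pi(u,t)=(u^2,t)$. The $V$-strands of $\id$ and of $H$ lie in a half plane bounded by $U$. The preimage of this half plane is a plane, in which their lifts are the flat tangles $\id$ and $\mathsf e$, respectively.

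The $V$-strand of $B$ is swept by a short horizontal segment of constant direction, whose center turns around $U$ by an angle $\varphi\in[0,2\pi]$. With respect to the radial direction, this segment turns by $-\varphi$. The map $u\mapsto u^2$ is conformal off the origin and preserves radial directions. Hence the center of each lifted segment turns by $\varphi/2$, while its direction turns by $\varphi/2-\varphi=-\varphi/2$. At $\varphi=2\pi$, we find that the lift of $B$ is the crossing $\mathsf x$ with one negative half twist on each of its two strands. It is therefore equal to
\begin{equation}\label{eq:liftB}
\mu^{-2}(A\cdot\id+A^{-1}\mathsf e)=-A^{-2}\cdot\id-A^{-4}\mathsf e=\zeta\cdot\id-\zeta^2\mathsf e,
\end{equation}
which is the lift of $\zeta\cdot\id-\zeta^2H$.
\end{proof}

\subsection{Chords on the unknot}

These relations are enough to evaluate any diagram on $U$, and no denominators occur.

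\begin{prop}\label{prop:unknot}
For every link with chords $(U,K)$, we have $P_N(U,K)\in\Z[q^{\pm1}]$ and
\[
P_N(U,K)(\zeta)=\langle\widetilde K\rangle.
\]
\end{prop}

\begin{proof}
By Lemma~\ref{lem:lift}, we may use its relations to simplify $K$, provided that the coefficients stay in $\Z[q^{\pm1}]$. Two ends of chords which are consecutive along $U$ form a copy of $H$. The relation $H=q^{-1}\cdot\id-q^{-2}B$ removes both of them. The number of ends is even, so we are reduced to the case where $K$ is a framed link in $S^3\setminus U$.

The next reduction is the usual one for links in a solid torus \cite{Tu2}. We regard $U$ as the vertical axis, closed at infinity, and project $K$ to the punctured horizontal plane. By \eqref{eq:kauffman} and induction on the number of crossings, we are free to change crossings. By the twist relation, we are also free to change framings. On the projection of each component, choose a base point at maximal distance from the axis. After changing crossings, the components lie in disjoint horizontal layers, and each one rises steadily from its base point and then returns along a vertical segment. The rising arc is a braid with one strand in the punctured plane, so it is determined by its winding number. The vertical segment can be pushed outside a cylinder containing this arc. Hence we may assume that $K$ consists of loops $O_{k_1},\dots,O_{k_s}$, placed one after another along $U$.

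In this case $P_N(U,K)=\prod_io_{k_i}$, by \eqref{eq:pk}. The lifts of the loops lie in disjoint balls, so it remains to compute $\langle\widetilde O_k\rangle$. We have $\mathsf e^2=\delta\mathsf e$ and $\delta=c(\zeta)$. Thus \eqref{eq:liftB} shows that $B^k$ lifts to $\zeta^k\cdot\id+b_k(\zeta)\mathsf e$. The closing arc of $O_k$ lifts to two flat arcs, one on each side of the axis. Using \eqref{eq:special}, we obtain
\[
\langle\widetilde O_k\rangle=\zeta^k\delta^2+b_k(\zeta)\delta=o_k(\zeta),
\]
as required.
\end{proof}

\section{Bands and chords}\label{section:bands}

We now consider two vertical $S$-strands, the left one oriented downwards and the right one upwards. The region between them lies on the left of both. Let $C\in{\rm End}(S^*\otimes S)$ be given by a horizontal chord across this region, and let $E$ be the cup-cap, see Figure~\ref{fig}. Replacing the identity by $E$ amounts to attaching a band along the chord. We have
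\begin{equation}\label{eq:CE}
E^2=d_SE,\qquad CE=EC=cE,
\end{equation}
because a chord next to a cup or a cap is a copy of $mm^\vee$.

\subsection{Eigenvalues of a chord}

The highest weights of the simple summands of $S^*\otimes S$ are $\varpi_j=\varepsilon_1+\dots+\varepsilon_j$, for $0\le j\le n$, together with $\varpi_n-2\varepsilon_n$ when $N$ is even. We say that a summand has \emph{type} $j$ in the first case and type $n$ in the second. Let us put
\[
c_j=(-1)^j\big(q^{-1-j}-q^{j-N-1}\big),
\]
so that $c_0=c$.

\begin{lemma}\label{lem:square}
The operator $C^2$ acts by $c_j^2$ on every summand of type $j$.
\end{lemma}

\begin{proof}
The diagram of $C^2$ contains a copy of $H$ on the right strand, and a copy of $H$ turned upside down on the left strand. Following \eqref{eq:clasp}, we replace the first by $q^{-1}\cdot\id-q^{-2}B$ and the second by $q^{-N}(B^{-1}-q^{-1}\cdot\id)$. Each of the four resulting diagrams has a single closed $V$-loop. In three of them the loop is linked with at most one strand, and it acts by $o_{-1}$, $o_0$ or $o_1$. In the fourth, the lower arc of the loop passes over both strands and the upper arc passes under both. This is the zero framed loop $Z$ around $S^*\otimes S$. By \eqref{eq:pk},
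\[
C^2=q^{-N-2}\big(q\,o_{-1}-o_0+q^{-1}o_1-Z\big)=q^{-N-2}\big(d_V-2+q^N+q^{-N}-Z\big).
\]
According to \eqref{eq:loop}, $Z$ acts on a summand of type $j$ by
\[
d_V+q^N+q^{-N}-q^{N-2j}-q^{2j-N}.
\]
Therefore $C^2$ acts by $q^{-N-2}(q^{N-2j}-2+q^{2j-N})=c_j^2$.
\end{proof}

\begin{prop}\label{prop:band}
Let $f(z)=(z+c)\prod_{j=1}^n(z^2-c_j^2)$. Then $f(c)$ is a unit of $\cO$ and
\[
E=\frac{d_S}{f(c)}\,f(C).
\]
\end{prop}

\begin{proof}
We have $c(\zeta)=\delta\ne0$ and
\[
c^2-c_j^2=q^{-N-2}(q^j-q^{-j})(q^{N-j}-q^{j-N}).
\]
For $1\le j\le n$, both $j$ and $N-j$ lie strictly between $0$ and $r$. As $\zeta^2$ has order $r$, these factors do not vanish at $\zeta$. So $f(c)$ is a unit.

On a summand of type $j\ge1$, both $E$ and $f(C)$ vanish, the latter by Lemma~\ref{lem:square}. Let $I$ be the sum of the trivial summands. If $N$ is odd, $I$ is the image of $E$, and the formula follows from \eqref{eq:CE}.

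If $N$ is even, $I$ is the sum of two lines, contained in $(S^+)^*\otimes S^+$ and $(S^-)^*\otimes S^-$. The operator $C$ exchanges these lines and $C^2=c^2$ on $I$. Hence $C|_I$ has the two simple eigenvalues $\pm c$. By \eqref{eq:CE}, $E/d_S$ is the projection onto the $c$-eigenspace along the other one. The same is true for $f(C)/f(c)$, since $f(-c)=0$.
\end{proof}

\subsection{The surgery color}

Let $g\in\C[z]$ be the specialization of $f(z)/f(c)$ at $q=\zeta$.

\begin{cor}\label{cor:kirby}
We have $g\equiv\omega/\omega(\delta)$ modulo $Q$.
\end{cor}

\begin{proof}
Since $\zeta^{-N-1}=-\zeta$, we get
\[
c_j(\zeta)=(-1)^j(\zeta^{-1-j}+\zeta^{1+j})=\lambda_j.
\]
So $g(\lambda_0)=1$ and $g(\pm\lambda_j)=0$ for $1\le j\le n$. We also have $g(-\lambda_0)=0$. If $N$ is odd, then $\nu-1=n$. If $N$ is even, then $\nu-1=N$, and $\lambda_{N-j}=-\lambda_j$ because $A^{2r}=-1$. In both cases $g$ vanishes at $\lambda_1,\dots,\lambda_{\nu-1}$. By (W2), the two polynomials agree at all the roots of $Q$, and these roots are simple.
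\end{proof}

\section{Invariants of the branched cover}\label{section:cover}

In this section, $L$ is any oriented link and $K$ is a framed link in its complement, possibly empty.

\subsection{A surgery presentation}\label{section:surgery}

Let $F$ be a connected Seifert surface of $L$, transverse to $K$. We write it as a disc with bands
\[
F=F_0\cup\beta_1\cup\dots\cup\beta_\ell,
\]
where the bands are thin and disjoint from $K$. We orient $F$ so that it lies on the right of $L$. Then $U=\partial F_0$ is an unknot, zero framed by $F_0$, and the bands $\beta_i$ are chords on $U$. Their lifts form a framed link
\[
\cL=\widetilde\beta_1\cup\dots\cup\widetilde\beta_\ell\subset\Sigma(U)=S^3.
\]

We use the following classical result of Montesinos \cite{Mo} and Akbulut--Kirby \cite[Section 2]{AK}, which also underlies \cite{Ga}. \emph{Surgery on $\cL$ gives the oriented manifold $\Sigma(L)$, and the linking matrix of $\cL$ is the symmetrized Seifert matrix of $F$.} In particular,
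\begin{equation}\label{eq:sign}
{\rm sign}(\cL)=\sigma(L).
\end{equation}
In this construction, the two branched covers are identified outside the solid tori lying over small balls around the bands. So the lift of $K$ to $\Sigma(U)$ becomes its lift to $\Sigma(L)$, and we denote both by $\widetilde K$.

\subsection{The main formula}

\begin{thm}\label{thm:main}
We have $d_S(\zeta)^2=\omega(\delta)$. With the choice $\cD=d_S(\zeta)$, for every oriented link $L$ and every framed link $K$ in its complement, $P_N(L,K)$ lies in $\cO$ and
\[
P_N(L,K)(\zeta)=\kappa^{\sigma(L)}\,\tau_r\big(\Sigma(L),\widetilde K\big).
\]
\end{thm}

\begin{proof}
We take the collar of $L$ inside $F$. In a small ball around the middle of $\beta_i$, the link $L$ consists of the two long sides of the band, which form a copy of $E$. Let us replace this copy by $C^{k_i}$, for each $i$. The band is then cut into two fingers attached to $F_0$, whose tips are joined by $k_i$ chords. Retracting the fingers inside $F$, we obtain the unknot $U$ with $k_i$ parallel copies of the chord $\beta_i$. We denote these copies by $\beta_i^{k_i}$.

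Write $f(z)/f(c)=\sum_ka_kz^k$, with $a_k\in\cO$. Proposition~\ref{prop:band} gives
\[
P_N(L,K)=d_S^{\,\ell}\sum_{k_1,\dots,k_\ell}a_{k_1}\cdots a_{k_\ell}\,P_N\big(U,\,K\cup\beta_1^{k_1}\cup\dots\cup\beta_\ell^{k_\ell}\big).
\]
By Proposition~\ref{prop:unknot}, all the terms lie in $\cO$ and the value of the sum at $\zeta$ is $\langle\cL(g)\cup\widetilde K\rangle$. From Corollary~\ref{cor:kirby} and (W1), we deduce
\begin{equation}\label{eq:almost}
P_N(L,K)(\zeta)=\left(\frac{d_S(\zeta)}{\omega(\delta)}\right)^{\ell}\big\langle\cL(\omega)\cup\widetilde K\big\rangle.
\end{equation}

Let us first apply \eqref{eq:almost} to the unknot, with $K=\emptyset$ and a Seifert surface of genus one. Then $\cL$ is a surgery presentation of $S^3$ with two components and signature zero. By (W3), $\langle\cL(\omega)\rangle=\omega(\delta)$. The left side of \eqref{eq:almost} is $1$, so $d_S(\zeta)^2=\omega(\delta)$.

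For general $(L,K)$, the right side of \eqref{eq:almost} is now $\cD^{-\ell}\langle\cL(\omega)\cup\widetilde K\rangle$. The statement follows from (W3), the presentation of Section~\ref{section:surgery} and \eqref{eq:sign}.
\end{proof}

Theorem~\ref{thm:mainintro} is the case $K=\emptyset$. Its second formula uses the fact that the signature of a knot is even.

\begin{remark}
For small $N$ and for a knot $L$, the invariant $P_N(L)$ is a familiar polynomial. It is the Jones polynomial at $t=q^{-1}$ for $N=3$, the $\mathfrak{sp}_4$ specialization of the Kauffman polynomial for $N=5$, and the $\mathfrak{sl}_4$ specialization of the HOMFLYPT polynomial for $N=6$. Together with the signature, they compute $\tau_5$, $\tau_7$ and $\tau_8$ of $\Sigma(L)$, respectively.

As a check of the conventions, take $N=3$, $A=-e^{2\pi i/5}$ and the right handed trefoil. Then $\zeta=e^{\pi i/5}$, $\omega=1+\delta z$, and $\cL$ is the Hopf link with framings $-2$, $-2$. Since $(-A^3)^{-2}=\zeta^{-2}$ and $\delta\lambda_1=-1$, the right side of \eqref{eq:almost} is
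\[
\frac{1+2\delta^2\zeta^{-2}-\delta^2\zeta^{-4}}{1+\delta^2}=\delta\zeta^{-1}.
\]
This is indeed the value of $t+t^3-t^4$ at $t=\zeta^{-1}$.\fin
\end{remark}

\subsection{Finite type invariants}

Recall that the Turaev--Viro invariant associated with $\tau_r$ is equal to $|\tau_r/\cD|^2$, see \cite{Tu3}.

\begin{cor}\label{cor:vassiliev}
Let $L_1$ and $L_2$ be oriented links on which all rational finite type invariants agree. Then, for every $r\ge5$ and every choice of $A$,
\[
\kappa^{\sigma(L_1)}\tau_r(\Sigma(L_1))=\kappa^{\sigma(L_2)}\tau_r(\Sigma(L_2)).
\]
In particular, $\Sigma(L_1)$ and $\Sigma(L_2)$ have the same Turaev--Viro invariants, and they have the same invariants $\tau_r$ if $\sigma(L_1)=\sigma(L_2)$.
\end{cor}

\begin{proof}
After the substitution $q^{1/4}=e^{h/4}$, the coefficient of $h^k$ in $P_N$ is a rational invariant of type at most $k$ \cite{BL}. Hence $P_N(L_1)=P_N(L_2)$ for all $N$. It remains to apply Theorem~\ref{thm:main} and to note that $|\kappa|=1$.
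\end{proof}

\begin{remark}
The root $A=e^{\pi i/r}$, with $r$ odd, is allowed in Theorem~\ref{thm:main}. It is the one used in the volume conjecture of Chen and Yang \cite{CY}. When $\Sigma(L)$ is hyperbolic, the growth of $|\tau_r|$ which they predict is therefore equivalent to a statement about large rank:
\[
\lim_{N\to\infty,\ N\ {\rm odd}}\ \frac{4\pi}{N}\log\Big|P_N(L)\big(-e^{-2\pi i/(N+2)}\big)\Big|={\rm Vol}(\Sigma(L)).
\]
Ohtsuki \cite{Oh} proved the conjecture for the hyperbolic integral surgeries on the figure eight knot. These are double branched covers of $S^3$ by \cite{Mo}, so the limit above holds for infinitely many links.\fin
\end{remark}

\section{Quantum representations in genus two}\label{section:genustwo}

From now on $N$ is odd. Let $G$ be the genus two surface obtained as the double cover of $S^2$ branched over six points, which we place inside a disc. The braid group ${\rm Br}_6$ acts on the marked disc. Its standard generators $\beta_1,\dots,\beta_5$ lift to Dehn twists which generate $\Mod(G)$. By \cite{BH}, the quotient of $\Mod(G)$ by the hyperelliptic involution is the quotient of ${\rm Br}_6$ by the relations
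\begin{equation}\label{eq:sphere}
\beta_1\cdots\beta_4\beta_5^2\beta_4\cdots\beta_1=1,\qquad(\beta_1\cdots\beta_5)^6=1.
\end{equation}

\subsection{The two spaces}

Let $\cV$ be the vector space attached to $G$ by the ${\rm SO}(3)$ theory of \cite{BHMV2}, and let $\rho_r:\Mod(G)\to{\rm PGL}(\cV)$ be the quantum representation. A framed link $\Gamma\subset G\times[0,1]$ acts on $\cV$ by an operator $T(\Gamma)$. The following properties will be used.
\begin{itemize}
\item (\cite{BHMV2}) We have $\rho_r(\phi)T(\Gamma)\rho_r(\phi)^{-1}=T(\phi(\Gamma))$, and $Q(T(\gamma))=0$ for every simple closed curve $\gamma$ on $G$.
\item (\cite{BHMV2}) A splitting of a closed manifold $M$ along $G$ gives $h\in\cV$ and $h^*\in\cV^*$ such that $\tau_r(M,\Gamma)=h^*(T(\Gamma)h)$ for all $\Gamma$.
\item (\cite{BHMV2}) The dimension of $\cV$ is the number of triples $(a_1,a_2,a_3)$ of even integers in $[0,N-1]$ which satisfy the triangle inequalities and $a_1+a_2+a_3\le2N$.
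\item (\cite{BW}) The operators $T(\Gamma)$ act irreducibly on $\cV$.
\end{itemize}
On the other side, let $W$ be the space of invariant vectors in $S^{\otimes6}$.

\begin{lemma}\label{lem:dim}
We have $\dim W\le\dim\cV$.
\end{lemma}

\begin{proof}
We may compute with $\so_N$. Let $\Lambda^a$ be the exterior powers of $\C^N$. Since $\Lambda^a\simeq\Lambda^{N-a}$, the module $S\otimes S$ is the sum of the $\Lambda^a$ with $a$ even and $0\le a\le N-1$. Hence $\dim W$ is the sum of the dimensions of the spaces of invariants in $\Lambda^{a_1}\otimes\Lambda^{a_2}\otimes\Lambda^{a_3}$, over all triples of such integers.

As $-\id$ acts trivially, these are invariants of ${\rm O}(N)$. By the first fundamental theorem, they are spanned by complete contractions. A contraction inside one factor is zero. So, up to sign, at most one contraction remains, and it exists only if the triangle inequalities hold. In an orthonormal basis, it is a sum over $(a_1+a_2+a_3)/2$ indices, any two of which occur in a common factor. These indices must be distinct, so the contraction vanishes unless $a_1+a_2+a_3\le 2N$.
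\end{proof}

Let $\mathcal A$ be the complex algebra spanned by isotopy classes of framed links in the product of the six punctured disc with $[0,1]$, the product being given by stacking. It acts on $\cV$ through $K\mapsto T(\widetilde K)$.

\begin{lemma}\label{lem:simple}
The $\mathcal A$-module $\cV$ is simple.
\end{lemma}

\begin{proof}
Every nonseparating simple closed curve $\gamma$ is isotopic to the preimage of an arc joining two branch points in the disc. The boundary of a neighborhood of this arc lifts to two parallel copies of $\gamma$. Hence $T(\gamma)^2$ lies in the image of $\mathcal A$. The numbers
\[
\lambda_j^2=2+A^{4(j+1)}+A^{-4(j+1)},\qquad 1\le j+1\le(r-1)/2,
\]
are distinct, because $A^4$ has order $r$. Since $Q(T(\gamma))=0$, the operator $T(\gamma)$ is a polynomial in its square, so it also lies in the image.

An essential separating curve bounds a one holed torus. In the skein algebra, it is a polynomial in three nonseparating curves of this torus \cite{BP}. Simple closed curves generate the skein algebra of $G$, so the image of $\mathcal A$ contains all the operators $T(\Gamma)$.
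\end{proof}

\subsection{Deformation of the representation}

We use the Weyl modules $V_\cO$ and $S_\cO$ of Lusztig's integral form. Their braidings, twists and duality morphisms are defined over $\cO$ \cite{Lu}. Since $S$ is minuscule, there is an isomorphism $S_\cO\simeq S_\cO^*$. The intersection $W_\cO=W\cap S_\cO^{\otimes6}$ is a free $\cO$-module of rank $\dim W$. It carries an action $R$ of ${\rm Br}_6$, and an action of $\mathcal A$ in which links are colored by $V$. We denote by $\overline W$ its specialization at $q=\zeta$.

\begin{thm}\label{thm:genustwo}
The action $R$ induces a homomorphism $\Mod(G)\to{\rm PGL}(W_\cO)$, whose specialization at $q=\zeta$ is equivalent to $\rho_r$. The resulting family of projective representations is nonconstant up to conjugation. In particular, $\rho_r$ is not locally rigid.
\end{thm}

\begin{proof}
The first braid in \eqref{eq:sphere} is the double braiding of $S$ with $S^{\otimes5}$. An invariant vector only involves the summands of $S^{\otimes 5}$ isomorphic to $S^*$, so this braid acts on $W$ by $\theta_S^{-2}$. The second braid is the full twist, and it acts by $\theta_S^{-6}$. Both are scalars, which gives the homomorphism.

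Next, we identify $\overline W$ with $\cV$ as an $\mathcal A$-module. Using $S_\cO\simeq S^*_\cO$ on the second, fourth and sixth strands, three adjacent cups define $w\in\overline W$ and the three matching caps define $w^*\in\overline W^{\,*}$. Together with the six vertical strands they form the zero framed unlink $U_3$, on which the isomorphisms cancel. The sphere between cups and caps lifts to a splitting of $\Sigma(U_3)$ along $G$. Since $\sigma(U_3)=0$, Theorem~\ref{thm:main} yields
\begin{equation}\label{eq:coeff}
w^*(a\,w)=\cD\,h^*(a\,h)\qquad\text{for all }a\in\mathcal A.
\end{equation}
For $a=1$ the left side is $\cD^3$, so $h$ and $h^*$ are nonzero.

If $aw=0$, then \eqref{eq:coeff} gives $h^*(a'ah)=0$ for every $a'\in\mathcal A$, and $ah=0$ by Lemma~\ref{lem:simple}. Hence $aw\mapsto ah$ is a well defined morphism $\mathcal Aw\to\cV$, which is onto by the same lemma. Lemma~\ref{lem:dim} now forces $\mathcal Aw=\overline W$ and shows that this morphism is an isomorphism.

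Let $\beta$ be a braid and let $\phi\in\Mod(G)$ be its lift. Conjugation by $R(\beta)$ on $\overline W$ and conjugation by $\rho_r(\phi)$ on $\cV$ both send the action of a link $K$ to that of $\beta(K)$. By Schur's lemma, these two operators are proportional under our isomorphism. This proves that the specialization is $\rho_r$.

Finally, $R(\beta_1^2)$ acts by $q^{j(N-j)}\theta_S^{-2}$ on the part of $W$ coming from the summand of highest weight $\varpi_j$ of the first factor $S\otimes S$. This part is nonzero for $j=0$ and $j=1$, because the same self-dual summand occurs in $S^{\otimes4}$. So $q^{N-1}$ is a ratio of two eigenvalues of $R(\beta_1^2)$. The set of such ratios is finite and depends only on the projective conjugacy class, whereas $q^{N-1}$ takes infinitely many values near $\zeta$. Therefore the family is nonconstant.
\end{proof}

\end{document}
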